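\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\Fc}{\mathcal F}
\newcommand{\A}{\mathsf A}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\title{Coordinate Subspaces Are the Hardest Case\\
for Every Randomly Signed and Permuted Sketch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize oblivious subspace embeddings.  Take any random or
deterministic matrix, and give its columns random signs and a random order.
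We prove that its worst distortion over all $d$-dimensional subspaces is,
up to an absolute constant, its distortion on one coordinate subspace.  The
statement holds for every even moment of order between $2\log d$ and $2d$,
and for higher orders after enlarging the coordinate subspace.  For
unit-norm columns it also holds in probability, with a polynomial change in
the failure probability.  No independence, sparsity or isotropy is assumed.
Thus the Nelson--Nguyen conjecture, recently proved by Heidary for
SparseStack, is equivalent to its coordinate case, and so is the
corresponding question for every other sketch with independent, identically
distributed symmetric columns.  As an application, a tight frame with the
restricted isometry property of order only $\log(d/\delta)$ embeds
$d$-dimensional subspaces in the optimal dimension
$O((d+\log(1/\delta))/\eps^2)$.  The proof expresses the moments of a random
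matching through a finite Fock-type model, and estimates that model in norms
weighted by the moments of a random column sample.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Subspace embeddings and random columns}

For $\Pi\in\R^{m\times n}$ and $U\in\R^{n\times d}$ with orthonormal columns,
write
\[
  E_\Pi(U)=U^\T\Pi^\T\Pi U-I_d .
\]
A random $\Pi$ is an \emph{oblivious subspace embedding} with parameters
$(d,\eps,\delta)$ if $\Prob\{\|E_\Pi(U)\|>\eps\}\le\delta$ for each such $U$.

The simplest test of this property takes $U$ to be $d$ random columns of the
identity.  It asks whether $d$ random columns of $\Pi$ are nearly
orthonormal.  Passing the test is necessary, and this is a standard source of
lower bounds~\cite{NN14}.  Upper bounds have to deal with an arbitrary $U$,
and they have been proved one distribution at a time.  For sparse matrices,
the optimal parameters conjectured by Nelson and Nguyen~\cite{NN13} were
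established only this year~\cite{Heidary}.  We show that passing the test is
also sufficient, whatever the distribution.

One normalization is needed.  Let $\Sigma$ be a uniformly random $n\times n$
signed permutation matrix, independent of $\Pi$.  The sketch $\Pi\Sigma$ has
the same number of rows and the same column sparsity as $\Pi$.  Its
worst-case error is no larger, as one sees by conditioning on $\Sigma$.  If
the columns of $\Pi$ are independent copies of a symmetric random vector, as
they are for SparseStack and CountSketch, then $\Pi\Sigma$ and $\Pi$ have the
same law.

\subsection{Main results}

Let $\I_k$ denote a uniformly random subset of $[n]$ with $\min\{k,n\}$
elements, independent of everything else.  Let $\Pi_S$ be the submatrix with
columns in $S$, and define the \emph{coordinate distortion}
\[
  \Delta_k=\bigl\|\Pi_{\I_k}^\T\Pi_{\I_k}-I\bigr\| .
\]
For $k\le n$ it has the law of the distortion of $\Pi\Sigma$ on the span of
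the first $k$ basis vectors.  The letter $C$ stands for absolute constants.

\begin{theorem}[Moments]\label{thm:main}
Let $\Pi$ be any random $m\times n$ matrix, let $1\le d\le n$, and let
$q\ge\max\{1,\log d\}$ be an integer.  Then
\[
  C^{-1}\bigl(\E\Delta_{d+q}^{2q}\bigr)^{1/2q}
  \le\sup_U\bigl(\E\|E_{\Pi\Sigma}(U)\|^{2q}\bigr)^{1/2q}
  \le C\bigl(\E\Delta_{d+q}^{2q}\bigr)^{1/2q},
\]
where $U$ ranges over the $n\times d$ matrices with orthonormal columns.  If
$d\ge\max\{2,q\}$, then $\Delta_{d+q}$ may be replaced by $\Delta_d$.
\end{theorem}

\begin{theorem}[Probabilities]\label{thm:tail}
Let $\Pi$ be any random $m\times n$ matrix whose columns are unit vectors.
Let $d,q\ge1$ be integers and let $0<\eps\le1$.  For every $n\times d$ matrix
$U$ with orthonormal columns,
\[
  \Prob\{\|E_{\Pi\Sigma}(U)\|>C\eps\}
  \le Cd^2\Bigl[\frac{(d+q)^2}{\eps^2}\,\Prob\{\Delta_{d+q}>\eps\}+e^{-q}\Bigr].
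\]
If $d\ge\max\{2,q\}$, then $\Delta_{d+q}$ may be replaced by $\Delta_d$.
\end{theorem}

So, when $\eps$ and the failure probability are inverse polynomials in $d$,
embedding one coordinate subspace is equivalent to embedding all subspaces.
The price is a constant factor in $\eps$ and a polynomial factor in the
failure probability.  In bounds that depend on $\log(d/\delta)$, such a
factor changes only the constants.

Theorem~\ref{thm:tail} also makes the embedding property testable.  Given
$\Pi$, one estimates $\Prob\{\Delta_{d+q}>\eps\}$ by drawing polynomially
many column subsets and computing their singular values.  No search over
subspaces is involved.

Both theorems come from the following inequality.

\begin{theorem}[Column-sampling inequality]\label{thm:linear}
Let $\Phi\in\R^{m\times n}$ and $U\in\R^{n\times d}$ be fixed, with
$\|U\|\le1$.  For all integers $q\ge1$ and $D\ge d+q$,
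\[
  \E\|\Phi\Sigma U\|^{2q}\le d\,C^{2q}\,\E\|\Phi_{\I_D}\|^{2q}.
\]
\end{theorem}

The reduction to coordinate subspaces also gives new embeddings.  Recall that
$\Phi$ has the \emph{restricted isometry property} of order $q$ and level
$\eps$ if $\|\Phi_S^\T\Phi_S-I\|\le\eps$ whenever $|S|\le q$.

\begin{corollary}[Restricted isometries of logarithmic order]\label{cor:rip}
Let $0<\eps,\delta\le1$ and $q=\lceil\log(2d/\delta)\rceil$, and let
$(d+q)/\eps^2\le m\le n$.  Suppose that $\Phi\in\R^{m\times n}$ satisfies
$\|\Phi\|^2\le n/m$ and has the restricted isometry property of order $q$ and
level $\eps$.  Then $\Phi\Sigma$ is an oblivious subspace embedding with
parameters $(d,C\eps,\delta)$.
\end{corollary}

In particular, every unit-norm tight frame of coherence at most $\eps/q$
qualifies.  Section~\ref{sec:apps} treats two examples.  One is a fixed
sparse matrix built from a Reed--Solomon code.  The other is the following.

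\begin{corollary}[One trigonometric transform]\label{cor:srtt}
Let $H$ be an orthogonal $n\times n$ matrix with entries at most $K/\sqrt n$
in absolute value, and let $R$ select $m$ distinct rows uniformly at random.
Let $0<\eps,\delta\le1$.  If
\[
  n\ge m\ge C\eps^{-2}\bigl(d+K^4\log^3(2n/\delta)\bigr),
\]
then $\sqrt{n/m}\,RH\Sigma$ is an oblivious subspace embedding with
parameters $(d,\eps,\delta)$.
\end{corollary}

\subsection{Related work}

\paragraph{Sparse and fast embeddings.}
Heidary~\cite{Heidary} proved that SparseStack is an oblivious subspace
embedding with $O((d+\log(1/\delta))/\eps^2)$ rows and
$O(\log(d/\delta)/\eps)$ nonzeros per column.  Earlier bounds, with
additional logarithmic or smaller factors, are due to Cohen~\cite{Cohen} and
to Chenakkod, Derezi\'nski and Dong~\cite{CDD}.  Tropp~\cite{Tropp26} treated
the lower edge, and Tikhomirov~\cite{Tikhomirov} treated the upper edge up to
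iterated logarithms.  Each of these arguments uses the law of the entries.
We know of no earlier comparison with coordinate subspaces that holds for all
distributions.

With signs but no permutation, the subsampled Hadamard transform needs order
$d\log d$ rows~\cite{Tropp11}.  Yang~\cite{Yang} removed the logarithm by
using two rounds of signs and transforms.  Corollary~\ref{cor:srtt} concerns
the version with one transform and a permutation described
in~\cite{MT}.  Random permutations are also used for fast dimension reduction
in~\cite{Chiclana}.

\paragraph{General criteria.}
Krahmer and Ward~\cite{KW} showed that random column signs turn a restricted
isometry into a Johnson--Lindenstrauss map.  Applied to a net of a subspace,
their theorem requires the restricted isometry property of order at least
$d$.  Corollary~\ref{cor:rip} requires order $\log(d/\delta)$, a norm bound
and a permutation.  The supremum in Theorem~\ref{thm:main} is the quantity in
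the OSE moment property of Cohen, Nelson and Woodruff~\cite{CNW}.  The
variable $\Delta_k$ is the subject of work on random
subdictionaries~\cite{RV,Tropp08}.

\paragraph{Methods.}
Three ideas are taken from~\cite{Heidary}: the passage to a simpler law by
conditional expectation, the three-level operator model, and the light-sector
inequality.  Lemma~\ref{lem:create}(c) is a weighted form of that inequality,
which~\cite{Heidary} relates to quantum cloning~\cite{KRK}.  Fock spaces are
also used for matrix concentration by Bandeira, Kunisky, Nizi\'c-Nikolac,
Pesenti and Wang~\cite{BKNPW}.  The law in Lemma~\ref{lem:shearer} is
Shearer's extremal measure for the local lemma~\cite{Shearer}.  Our additions
are an exact model for random matchings and the weights of
Section~\ref{sec:weights}.

\subsection{Overview of the proof}

\emph{A locally dependent matching} (Section~\ref{sec:matching}).
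We replace $\Sigma$ by a random partial matching in which disjoint edges are
independent.  This costs a factor $4$ in the norm.  Fully independent entries
would not do: they repeat rows and columns, and the repetitions cost a
logarithmic factor.

\emph{A pattern model} (Section~\ref{sec:model}).
Multiplication by one entry of the matching acts on centered monomials by
creating, deleting or toggling an edge.  Creating an edge may first remove
two conflicting ones.  A moment of order $2q$ is then the empty-pattern
coefficient of a product of $2q$ explicit operators.

\emph{Weights} (Sections~\ref{sec:weights} and~\ref{sec:estimates}).
The ordinary norms of these operators are governed by the worst set of $2q$
columns of $\Phi$, however improbable that set is.  We therefore weight a
pattern by a moment of the norm of its columns \emph{together with a fresh
sample of $D$ columns}.  Because of the fresh sample, one more random column
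changes the weight by only a constant factor on average.  Each operator is
then bounded by a constant, provided the order of the moment drops by one at
each step.  This proves Theorem~\ref{thm:linear}.

\emph{Gram errors} (Section~\ref{sec:proof}).
After decoupling, Theorem~\ref{thm:linear} is applied once on each side of
$\Pi^\T\Pi-I$.

\subsection{Notation and conventions}

The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is
the Frobenius norm.  Logarithms are natural.  For a square matrix $G$, the
submatrix with rows $S$ and columns $S'$ is $G_{S,S'}$, and $G[S]=G_{S,S}$.
We write $S+j$ for $S\cup\{j\}$, also when $j\in S$.

In Sections~\ref{sec:matching}--\ref{sec:estimates} we fix $\Phi,U,q,D$ as in
Theorem~\ref{thm:linear}.  We assume $\Phi\ne0$ and $D<n$, since the theorem
is trivial otherwise.  The columns of $\Phi$ are $\phi_j$, and the rows of
$U$ are $u_i^\T$.  We call $i\in[n]$ a \emph{site} and $j\in[n]$ a
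\emph{column}.  An \emph{edge} is a pair $f=(i,j)$; whenever $f$ appears in a
formula, $i$ and $j$ are its endpoints.  A \emph{matching} is a set of edges
with distinct sites and distinct columns.  From $\|U\|\le1$ we have
\begin{equation}\label{eq:frame}
  \sum_i\langle u_i,x\rangle^2\le\|x\|^2,\qquad
  \Bigl\|\sum_ia_iu_i\Bigr\|^2\le\sum_ia_i^2,\qquad
  \sum_i\|u_i\|^2\le d .
\end{equation}
Finally, put
\[
  \theta=\frac1{4n},\qquad
  F(S)=\|\Phi_S\|^2=\Bigl\|\sum_{j\in S}\phi_j\phi_j^\T\Bigr\| .
\]

\section{Reduction to a locally dependent matching}\label{sec:matching}

\begin{lemma}\label{lem:shearer}
There is a random matching $\M$, with a law invariant under permutations of
the sites and of the columns, such that
$\Prob\{\mu\subset\M\}=\theta^{|\mu|}$ for every matching $\mu$.
\end{lemma}

\begin{proof}
For $0\le a,b\le n$, let $Z_{a,b}=\sum_\nu(-\theta)^{|\nu|}$, summed over the
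matchings of the complete bipartite graph $K_{a,b}$.  Then $Z_{a,b}=Z_{b,a}$,
$Z_{a,0}=1$, and
\[
  Z_{a,b}=Z_{a-1,b}-\theta b\,Z_{a-1,b-1}\qquad(a,b\ge1).
\]
We claim that $Z_{a,b}\ge Z_{a-1,b}/2>0$ for $a\ge1$.  This is clear for
$b=0$.  For $b\ge1$, induction on $a+b$ and symmetry give
$0<Z_{a-1,b-1}\le2Z_{a-1,b}$.  Hence
$Z_{a,b}\ge(1-2\theta b)Z_{a-1,b}\ge Z_{a-1,b}/2$.  Now define
\[
  \Prob\{\M=\nu\}=\theta^{|\nu|}Z_{n-|\nu|,n-|\nu|}
  =\sum_{\nu'\supset\nu}(-1)^{|\nu'|-|\nu|}\theta^{|\nu'|},
\]
where $\nu'$ runs over matchings.  These numbers are positive.  By
inclusion--exclusion, their sum over $\nu\supset\mu$ is $\theta^{|\mu|}$.
The case $\mu=\varnothing$ shows that they sum to one.
\end{proof}

Let $\xi_f$ be an independent random sign if $f\in\M$, and let $\xi_f=0$
otherwise.  Two facts will be used.  If $f\ne f'$ share an endpoint, then
$\xi_f\xi_{f'}=0$.  If $\mu$ is a matching, then the variables
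$(\xi_f)_{f\in\mu}$ are independent, with $\E\xi_f=0$ and
$\E\xi_f^2=\theta$.  Set
\[
  M=\sum_f\xi_f\,\phi_ju_i^\T .
\]

\begin{proposition}[Transfer]\label{prop:transfer}
$\E\|\Phi\Sigma U\|^{2q}\le4^{2q}\,\E\tr(M^\T M)^q$.
\end{proposition}

\begin{proof}
Given its size, $\M$ is a uniformly random matching.  So we can generate
$(\xi_f)$ by drawing $\Sigma$, drawing the size $|\M|$ independently, and
keeping that many uniformly chosen nonzero entries of $\Sigma$.  Each entry
is kept with probability $\E|\M|/n=n\theta=1/4$.  Therefore
$\E[M\mid\Sigma]=\Phi\Sigma U/4$.  Apply Jensen's inequality and
$\|M\|^{2q}\le\tr(M^\T M)^q$.
\end{proof}

\section{A finite pattern model for the moments}\label{sec:model}

A \emph{pattern} $\tau$ is a matching whose edges are each marked
\emph{light} or \emph{heavy}.  Its number of edges is $|\tau|$.  Put
$\eta_f=\xi_f^2-\theta$ and
\[
  \chi_\tau=\theta^{-|\tau|/2}\prod_{f\text{ light}}\xi_f
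  \prod_{f\text{ heavy}}\eta_f .
\]
By independence along a matching, $\E\chi_\tau=0$ unless
$\tau=\varnothing$.  The $\chi_\tau$ are not orthogonal, and we never use
their $L_2$ norms.

Let $\Fc$ be the Euclidean space with an orthonormal basis $|\tau\rangle$
indexed by patterns.  We define four kinds of operators on $\Fc$.  Each one
sends a basis vector to zero if its rule does not apply.
\begin{itemize}
\item $c_f$ adds $f$ as a light edge, if the pattern uses neither endpoint of
  $f$.  Its adjoint $c_f^*$ deletes $f$ if $f$ is a light edge.
\item $r_i$ removes a heavy edge at site $i$ and multiplies by
  $-\sqrt\theta$.
\item $r_j'$ removes a heavy edge at column $j$ and multiplies by
  $-\sqrt\theta$.
\item $t_f$ turns the light edge $f$ into a heavy one.  It turns the heavy
  edge $f$ into a light one and multiplies by $1+\theta$.
\end{itemize}
The operators $r_i$ and $r_j'$ commute.  Set
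\begin{equation}\label{eq:J}
  J_f=\sqrt\theta\,c_f(1+r_i)(1+r_j')+\sqrt\theta\,c_f^*+t_f .
\end{equation}

\begin{lemma}\label{lem:intertwine}
The linear map $|\tau\rangle\mapsto\chi_\tau$ sends $J_f|\tau\rangle$ to
$\xi_f\chi_\tau$.
\end{lemma}

\begin{proof}
Suppose that $f$ is light in $\tau$.  The first term of \eqref{eq:J}
vanishes, and the other two express $\xi_f^2=\theta+\eta_f$.

Suppose that $f$ is heavy in $\tau$, and let $\tau'$ be $\tau$ with $f$ made
light.  Then
$(1+r_i)(1+r_j')|\tau\rangle=|\tau\rangle-2\sqrt\theta\,|\tau-f\rangle$.  So
$J_f|\tau\rangle=(-2\theta+1+\theta)|\tau'\rangle$, which agrees with
$\xi_f\eta_f=(1-\theta)\xi_f$.

Suppose finally that $f\notin\tau$, so that only the first term acts.  If $f$
meets a light edge of $\tau$, both sides vanish.  Otherwise $f$ meets
$k\le2$ heavy edges $f'$, and $\xi_f\eta_{f'}=-\theta\xi_f$ for each of them.
Let $\tau'$ be $\tau$ with these edges removed and $f$ added as a light edge.
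Then $\xi_f\chi_\tau=\sqrt\theta\,(-\sqrt\theta)^k\chi_{\tau'}$.  In
\eqref{eq:J}, the only term that survives $c_f$ is the one that removes all
$k$ edges, and it has the same coefficient.
\end{proof}

Define $\A:\R^d\otimes\Fc\to\R^m\otimes\Fc$ and
$\A':\R^m\otimes\Fc\to\R^d\otimes\Fc$ by
\[
  \A=\sum_f\phi_ju_i^\T\otimes J_f,\qquad
  \A'=\sum_fu_i\phi_j^\T\otimes J_f .
\]
By Lemma~\ref{lem:intertwine} they represent multiplication by $M$ and by
$M^\T$.  Taking an expectation reads off the coefficient of the empty
pattern.  Hence, for $x\in\R^d$,
\begin{equation}\label{eq:vacuum}
  \E\,x^\T(M^\T M)^qx
  =\bigl\langle x\otimes|\varnothing\rangle,\,
   (\A'\A)^q\,(x\otimes|\varnothing\rangle)\bigr\rangle .
\end{equation}
Each application of $\A$ or $\A'$ raises the number of edges by at most one.

\section{Sampling weights}\label{sec:weights}

A \emph{weight} is a positive function on the subsets of $[n]$.  We call a
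pair of weights $(v,v^+)$ \emph{admissible} if, for every $S\subset[n]$,
\begin{align}
  v(S)F(S)&\le v^+(S),\tag{W1}\\
  \frac1n\sum_{j=1}^nv(S+j)F(S+j)&\le e\,v^+(S),\tag{W2}\\
  \frac Dn\Bigl\|\sum_{j=1}^nv(S+j)\,\phi_j\phi_j^\T\Bigr\|&\le e\,v^+(S),\tag{W3}\\
  \frac1n\sum_{j=1}^n\frac{w(S)}{w(S+j)}&\le e
  \qquad\text{for }w\in\{v,v^+\}.\tag{W4}
\end{align}
The weights that we use are
\[
  w_k(S)=\E\,F(S\cup\I_D)^k\quad(1\le k\le q),\qquad w_0=1 .
\]
They are positive because $\Phi\ne0$.  Note that
$w_q(\varnothing)=\E\|\Phi_{\I_D}\|^{2q}$.

\begin{lemma}\label{lem:weights}
For $0\le k<q$, the pairs $(w_k,w_{k+1})$ and $(1/w_{k+1},1/w_k)$ are both
admissible.
\end{lemma}

\begin{proof}
Since $F$ is increasing, each $w_k$ is increasing in $S$.  Also
\begin{equation}\label{eq:w-basic}
  F(S)w_k(S)\le w_{k+1}(S),\qquad
  \frac Dn\|\Phi\|^2w_k(S)\le w_1(S)w_k(S)\le w_{k+1}(S).
\end{equation}
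The second chain uses
$\E\sum_{j\in\I_D}\phi_j\phi_j^\T=(D/n)\Phi\Phi^\T$ and H\"older's
inequality.

Write $\I'=\I_{D+1}$.  Each element of $S\cup\I'$ lies in at least $D$ of the
$D+1$ sets $S\cup(\I'\setminus\{a\})$, $a\in\I'$.  So $F(S\cup\I')$ is at
most $1+1/D$ times the average of $F$ over these sets.  Each
$\I'\setminus\{a\}$ with $a$ uniform in $\I'$ has the law of $\I_D$.  By
Jensen's inequality and $q\le D$,
\begin{equation}\label{eq:one-more}
  \E F(S\cup\I')^l\le e\,w_l(S)\qquad(0\le l\le q).
\end{equation}

Next let $j$ be uniform in $[n]$ and independent of $\I_D$.  If
$j\in\I_D$, enlarge $\I_D+j$ by a uniformly chosen new element.  In either
case we obtain a copy of $\I'$ that contains $\I_D+j$ and in which $j$ is a
uniform element.  With \eqref{eq:one-more}, this gives
\begin{equation}\label{eq:doubling}
  \frac1n\sum_jw_l(S+j)\le e\,w_l(S)\qquad(0\le l\le q).
\end{equation}
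For a unit vector $y\in\R^m$ it also gives
\begin{equation}\label{eq:aligned}
  \frac1n\sum_jw_k(S+j)\langle\phi_j,y\rangle^2
  \le\E\Bigl[\frac{F(S\cup\I')^k}{D+1}\sum_{j\in\I'}\langle\phi_j,y\rangle^2\Bigr]
  \le\frac{e\,w_{k+1}(S)}{D+1}.
\end{equation}

For both pairs, (W1) is the first inequality of \eqref{eq:w-basic}.  For
$(w_k,w_{k+1})$, condition (W2) follows from (W1) and \eqref{eq:doubling},
condition (W3) is \eqref{eq:aligned}, and (W4) follows from monotonicity.
For $(1/w_{k+1},1/w_k)$, condition (W2) follows from (W1) and monotonicity,
condition (W3) follows from monotonicity and the second chain of
\eqref{eq:w-basic}, and (W4) is \eqref{eq:doubling}.
\end{proof}

\section{Weighted operator estimates}\label{sec:estimates}

We evaluate a set function at a pattern by applying it to the set of columns
of the pattern.  Thus $v(\sigma+j)$ is the value of $v$ on the columns of
$\sigma$ together with $j$.  For
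$\psi=\sum_\tau\psi(\tau)\otimes|\tau\rangle$, with scalar or vector
coefficients, and for $v\ge0$, put
\[
  \|\psi\|_v^2=\sum_\tau v(\tau)\|\psi(\tau)\|^2 .
\]
We abbreviate $v^j(S)=v(S+j)$ and $\tilde v^j(S)=v(S+j)F(S+j)$.  If $v$
satisfies the inequality in (W4), then so does $v^j$.

\begin{lemma}[Removal]\label{lem:remove}
Let $y\in\Fc$.
\begin{enumerate}
\item[(a)] If a weight $w$ satisfies the inequality in \textup{(W4)}, then
  $\|r_iy\|_w^2\le\sum_{\tau\text{ using site }i}w(\tau)y(\tau)^2$.
\item[(b)] If $w\ge0$ and $w(S+j)=w(S)$ for all $S$, then
  $\|r_j'y\|_w\le\frac12\|y\|_w$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficient $(r_iy)(\sigma)$ equals $-\sqrt\theta\sum_jy(\sigma_j)$,
where $\sigma_j$ is $\sigma$ with the heavy edge $(i,j)$ added, and the sum
is over those $j$ for which this is a pattern.  By the Cauchy--Schwarz
inequality and (W4),
\[
  w(\sigma)\,(r_iy)(\sigma)^2\le\theta en\sum_jw(\sigma_j)\,y(\sigma_j)^2 .
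\]
Each pattern with a heavy edge at $i$ arises from one pair $(\sigma,j)$, and
$\theta en\le1$.  This proves (a).  In (b) the sum runs over at most $n$
sites and the weight does not change, so the factor is $\theta n=1/4$.
\end{proof}

\begin{lemma}[Creation]\label{lem:create}
Let $v$ be a weight.  Let $y_f\in\Fc$ be arbitrary, and let $b_j\in\Fc$ be
supported on patterns with fewer than $2q$ edges.  Then
\begin{enumerate}
\item[(a)] $\bigl\|\sum_f\phi_j\otimes c_fy_f\bigr\|_v^2
  \le\sum_f\|y_f\|_{\tilde v^j}^2$;
\item[(b)] $\bigl\|\sum_fu_i\otimes c_fy_f\bigr\|_v^2
  \le\sum_f\|y_f\|_{v^j}^2$;
\item[(c)] $\bigl\|\sum_fu_i\otimes c_fb_j\bigr\|_v^2
  \le(d+2q)\sum_j\|b_j\|_{v^j}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the coefficient of $|\tau\rangle$ is $\sum_f\phi_j\,y_f(\tau-f)$,
summed over the light edges of $\tau$.  These edges have distinct columns, so
its squared norm is at most $F(\tau)\sum_fy_f(\tau-f)^2$.  Multiply by
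$v(\tau)$, sum over $\tau$, and substitute $\sigma=\tau-f$.  Part (b) is the
same, using that the sites are distinct and \eqref{eq:frame}.

For (c), expand $\|\sum_fu_i\,b_j(\tau-f)\|^2$ over ordered pairs
$f=(i,j)$, $f'=(i',j')$ of light edges of $\tau$.  The terms with $f=f'$
contribute at most
\[
  \sum_i\|u_i\|^2\sum_j\|b_j\|_{v^j}^2\le d\sum_j\|b_j\|_{v^j}^2 .
\]
For the other terms, fix $\rho=\tau-f-f'$ and the columns $j\ne j'$.  Their
contribution is
\[
  v(\rho+j+j')\sum_{i\ne i'}\langle u_i,u_{i'}\rangle\;
  b_j\bigl(\rho+(i',j')\bigr)\,b_{j'}\bigl(\rho+(i,j)\bigr),
\]
where $i,i'$ run over the sites not used by $\rho$ and the added edges are
light.  The matrix $UU^\T$ with its diagonal removed is a difference of two
positive semidefinite contractions, so its norm is at most one.  The
contribution is therefore at most
\[
  \tfrac12\,v(\rho+j+j')\Bigl[\sum_{i'}b_j\bigl(\rho+(i',j')\bigr)^2
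  +\sum_ib_{j'}\bigl(\rho+(i,j)\bigr)^2\Bigr].
\]
Sum over $\rho,j,j'$.  The two halves are equal by symmetry.  In the first, a
term $v(\sigma+j)b_j(\sigma)^2$ appears at most once for each light edge of
$\sigma$, hence fewer than $2q$ times.
\end{proof}

\begin{proposition}[One step]\label{prop:step}
Suppose that $(v,v^+)$ and $(1/v^+,1/v)$ are admissible.  If $\psi$ is
supported on patterns with fewer than $2q$ edges, and lies in the domain of
the operator concerned, then
\[
  \|\A\psi\|_v\le C\|\psi\|_{v^+},\qquad\|\A'\psi\|_v\le C\|\psi\|_{v^+}.
\]
\end{proposition}

\begin{proof}
We treat the three terms of \eqref{eq:J} separately.

\medskip\noindent\emph{Creation in $\A$.}
With $y_i=(1+r_i)u_i^\T\psi\in\Fc$, this part of $\A\psi$ is
$\sqrt\theta\sum_f\phi_j\otimes c_f(1+r_j')y_i$.  Use
Lemmas~\ref{lem:create}(a) and~\ref{lem:remove}(b), then (W2), then
Lemma~\ref{lem:remove}(a) and \eqref{eq:frame}.  The squared norm is at most
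\[
  \frac94\,\theta\sum_{i,j}\|y_i\|_{\tilde v^j}^2
  \le\frac{9e}{16}\sum_i\|y_i\|_{v^+}^2
  \le\frac{9e}4\sum_i\|u_i^\T\psi\|_{v^+}^2
  \le\frac{9e}4\|\psi\|_{v^+}^2 .
\]

\noindent\emph{Creation in $\A'$.}
With $b_j=(1+r_j')\phi_j^\T\psi\in\Fc$, this part of $\A'\psi$ is
\[
  \sqrt\theta\sum_fu_i\otimes c_fb_j+\sqrt\theta\sum_fu_i\otimes c_fr_ib_j .
\]
Bound the first sum by Lemma~\ref{lem:create}(c).  For the second use
Lemma~\ref{lem:create}(b).  Since a pattern in the support of $b_j$ uses
fewer than $2q$ sites, Lemma~\ref{lem:remove}(a) gives
$\sum_i\|r_ib_j\|_{v^j}^2\le2q\|b_j\|_{v^j}^2$.  So each of the two sums has
squared norm at most
\[
  \theta(d+2q)\sum_j\|b_j\|_{v^j}^2
  \le\frac{D}{2n}\cdot\frac94\sum_j\|\phi_j^\T\psi\|_{v^j}^2
  \le\frac{9e}8\|\psi\|_{v^+}^2 .
\]
Here we used $d+2q\le2D$, Lemma~\ref{lem:remove}(b) and (W3).

Both creation estimates use only the admissibility of $(v,v^+)$.  Both remain
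true if the factors $1+r_i$ and $1+r_j'$ are omitted.

\medskip\noindent\emph{Deletion.}
The adjoint of $\sqrt\theta\sum_f\phi_ju_i^\T\otimes c_f^*$ is
$\sqrt\theta\sum_fu_i\phi_j^\T\otimes c_f$, and the norm dual to
$\|\cdot\|_v$ is $\|\cdot\|_{1/v}$.  So the bound for the deletion part of
$\A$ is the creation bound for $\A'$, without removals, for the pair
$(1/v^+,1/v)$.  The test vectors can be taken supported on patterns with
fewer than $2q$ edges.  The deletion part of $\A'$ is dual to creation in
$\A$ in the same way.

\medskip\noindent\emph{Toggling.}
For $f\in\tau$, let $\tau^f$ be $\tau$ with the mark of $f$ changed.  It has
the same columns as $\tau$.  The coefficient of $|\tau\rangle$ in the
toggling part of $\A\psi$ has squared norm at most
\[
  (1+\theta)^2F(\tau)\sum_{f\in\tau}\langle u_i,\psi(\tau^f)\rangle^2 .
\]
For $\A'\psi$ the corresponding bound is
$(1+\theta)^2\sum_{f\in\tau}\langle\phi_j,\psi(\tau^f)\rangle^2$.  Multiply
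by $v(\tau)$, sum over $\tau$, and substitute $\sigma=\tau^f$.  In both cases
the total is at most
$(1+\theta)^2\sum_\sigma v(\sigma)F(\sigma)\|\psi(\sigma)\|^2$.  By (W1),
this is at most $2\|\psi\|_{v^+}^2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{The column-sampling inequality}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $x\in\R^d$ be a unit vector and $\psi_0=x\otimes|\varnothing\rangle$.
Obtain $\psi_1,\dots,\psi_{2q}$ by applying $\A$ and $\A'$ alternately.  Then
$\psi_t$ is supported on patterns with at most $t$ edges.  Use the weights
\[
  (v_0,v_1,\dots,v_{2q})=(w_q,\dots,w_1,\,1,\,1/w_1,\dots,1/w_q).
\]
By Lemma~\ref{lem:weights}, Proposition~\ref{prop:step} applies to each pair
$(v_t,v_{t-1})$.  Hence
\[
  \frac{\|\psi_{2q}(\varnothing)\|}{\sqrt{w_q(\varnothing)}}
  \le\|\psi_{2q}\|_{v_{2q}}\le C^{2q}\|\psi_0\|_{v_0}
  =C^{2q}\sqrt{w_q(\varnothing)} .
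\]
By \eqref{eq:vacuum}, $\E\,x^\T(M^\T M)^qx\le C^{2q}\E\|\Phi_{\I_D}\|^{2q}$.
Sum over an orthonormal basis of $\R^d$ and apply
Proposition~\ref{prop:transfer}.
\end{proof}

\subsection{From column samples to Gram errors}

Put $G=\Pi^\T\Pi-I$ and $D=d+q$.  Then
$E_{\Pi\Sigma}(U)=U^\T\Sigma^\T G\Sigma U$ and $\Delta_k=\|G[\I_k]\|$.  We
condition on $\Pi$ in the upper bounds and average over $\Pi$ at the end.
Two reductions are needed.  In both, $h$ is a nondecreasing convex function
on $[0,\infty)$.

\paragraph{Changing the sample size.}
The variables $\Delta_k$ increase stochastically with $k$.  Moreover,
\begin{equation}\label{eq:size}
  \E h(\Delta_{4k})\le\E h(144\,\Delta_k)\qquad(k\ge2).
\end{equation}
To see this, split $\I_{4k}$ at random into $12$ parts of size at most
$\lfloor k/2\rfloor$.  Each of the $144$ resulting blocks of $G[\I_{4k}]$ is
a submatrix of $G[S]$ for a uniformly random $S$ with at most $k$ elements.
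Now use the triangle inequality and convexity.

\paragraph{Decoupling.}
Let $G^\circ$ be $G$ with its diagonal set to zero, and let $V$ be a
uniformly random subset of the sites.  A given ordered pair $i\ne i'$
satisfies $i\in V$, $i'\notin V$ with probability $1/4$.  Let $B$ be the
image of $V$ under the permutation underlying $\Sigma$.  Jensen's inequality
gives
\begin{equation}\label{eq:decouple}
  \E h\bigl(\|U^\T\Sigma^\T G^\circ\Sigma U\|\bigr)
  \le\E h\bigl(4\|U_1^\T\Sigma_1^\T G_{B,B^c}\Sigma_2U_2\|\bigr).
\end{equation}
Here $U_1,U_2$ consist of the rows of $U$ in $V$ and in $V^c$, and
$\Sigma_1,\Sigma_2$ are the restrictions of $\Sigma$ to these sets.  Given
$V$ and $B$, the matrices $\Sigma_1$ and $\Sigma_2$ are independent uniform
signed bijections, and $\|U_1\|,\|U_2\|\le1$.

Let $\J_1\subset B$ and $\J_2\subset B^c$ be independent uniform subsets of
sizes $\min\{D,|B|\}$ and $\min\{D,|B^c|\}$.  Given $V$, their union is a
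uniform subset of $[n]$ with at most $2D$ elements.  Hence
\begin{equation}\label{eq:block}
  \E h(\|G_{\J_1,\J_2}\|)\le\E h(\Delta_{2D}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:linear} to $\Sigma_2$, with
$\Phi=U_1^\T\Sigma_1^\T G_{B,B^c}$.  Transpose the result, and apply the
theorem to $\Sigma_1$, with $\Phi=G_{\J_2,B}$.  With \eqref{eq:decouple} and
\eqref{eq:block}, this gives
\[
  \E\|U^\T\Sigma^\T G^\circ\Sigma U\|^{2q}\le d^2C^{2q}\,\E\Delta_{2D}^{2q}.
\]
For the diagonal part let $\Lambda=\operatorname{diag}(|G_{jj}|^{1/2})$.
Then $\|U^\T\Sigma^\T(G-G^\circ)\Sigma U\|\le\|\Lambda\Sigma U\|^2$.
Theorem~\ref{thm:linear}, with $2q$ in place of $q$ and sample size $2D$,
gives
\[
  \E\|\Lambda\Sigma U\|^{4q}
  \le d\,C^{4q}\,\E\max_{j\in\I_{2D}}|G_{jj}|^{2q}
  \le d\,C^{4q}\,\E\Delta_{2D}^{2q}.
\]
Since $d^{1/q}\le e$, the upper bound follows from \eqref{eq:size} with
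$k=D$.  If $d\ge\max\{2,q\}$, then $2D\le4d$ and we may take $k=d$ instead.

For the lower bound, suppose first that $d\ge\max\{2,q\}$.  The variable
$\Delta_d$ has the law of $\|E_{\Pi\Sigma}(U)\|$ for a coordinate subspace,
and \eqref{eq:size} compares it with $\Delta_D$.  In the remaining case
$D\le2q$.  Take a $1/4$-net $\mathcal N$ of the unit sphere of the first
$\min\{D,n\}$ coordinates, with $|\mathcal N|\le9^D\le9^{2q}$.  Then
\[
  \E\Delta_D^{2q}\le2^{2q}\sum_{x\in\mathcal N}\E|x^\T\Sigma^\T G\Sigma x|^{2q}
  \le18^{2q}\sup_U\E\|E_{\Pi\Sigma}(U)\|^{2q},
\]
because each $x$ lies in a $d$-dimensional subspace.
\end{proof}

\subsection{From moments to probability}

We use the inequality of van den Berg and Jonasson~\cite{BJ}.  It states that
if $\mathcal A$ and $\mathcal B$ are increasing families of subsets of $[n]$,
then the probability that $\I_D$ contains a member of $\mathcal A$ and a
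disjoint member of $\mathcal B$ is at most
$\Prob\{\I_D\in\mathcal A\}\,\Prob\{\I_D\in\mathcal B\}$.  By induction,
$\I_D$ contains $k$ disjoint members of $\mathcal A$ with probability at most
$\Prob\{\I_D\in\mathcal A\}^k$.

\begin{lemma}\label{lem:tail}
In the setting of Theorem~\ref{thm:linear}, for every $\lambda>0$,
\[
  \E\bigl(\|\Phi\Sigma U\|-C\lambda\bigr)_+^2
  \le Cd\Bigl[\E\bigl(\|\Phi_{\I_D}\|-\lambda\bigr)_+^2+\lambda^2e^{-q}\Bigr].
\]
\end{lemma}

\begin{proof}
The case $D\ge n$ is trivial.  Let $D<n$, write $\I=\I_D$, and scale so that
$\lambda=1$.  Let $\gamma$ be the quantity in square brackets.  For any
matrix $\Psi$ with $n$ columns, the independence of the signs gives
\begin{equation}\label{eq:frob}
  \E\|\Psi\Sigma U\|_F^2\le\frac dn\|\Psi\|_F^2 .
\end{equation}
If $\gamma\ge1/e$, this already yields
$\E\|\Phi\Sigma U\|^2\le d\,\E\|\Phi_\I\|^2\le2d(1+\gamma)\le Cd\gamma$.
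So assume $\gamma<1/e$, and note that $\Prob\{\|\Phi_\I\|>2\}\le\gamma$.  Let
$L=\{j:\|\phi_j\|>2\}$.  Write $\Phi=\Phi'+\Phi''$, where $\Phi''$ keeps the
columns in $L$ and $\Phi'$ keeps the others.

\medskip\noindent\emph{Long columns.}
For $j\in L$,
\[
  \Prob\{\I\cap L=\{j\}\}\ge\frac Dn\,\Prob\{\I\cap L=\varnothing\}\ge\frac D{2n}.
\]
These events are disjoint, and $\|\Phi_\I\|-1\ge\|\phi_j\|/2$ on the one
indexed by $j$.  Hence $(D/8n)\|\Phi''\|_F^2\le\gamma$.  By \eqref{eq:frob},
$\E\|\Phi''\Sigma U\|^2\le8\gamma$.

\medskip\noindent\emph{Short columns.}
Suppose that $\|\Phi_\I'\|^2>8k$ for an integer $k\ge1$.  Then
$\sum_{j\in\I\setminus L}\langle\phi_j,y\rangle^2>8k$ for some unit vector
$y$, and each term is at most $4$.  Grouping the terms greedily gives $k$
disjoint sets $S\subset\I$ with $\|\Phi_S\|>2$.  Therefore
$\Prob\{\|\Phi_\I'\|^2>8k\}\le\gamma^k$.

Let $l=\lceil\log(1/\gamma)\rceil$.  Then $2\le l\le q$ and
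$e^{-l}\le\gamma\le e^{-l/2}$, so
\[
  \E\|\Phi_\I'\|^{2l}\le\sum_{k\ge1}(8k)^le^{-l(k-1)/2}\le C^{l}.
\]
By Theorem~\ref{thm:linear}, the variable $Z=\|\Phi'\Sigma U\|$ satisfies
$\E Z^{2l}\le d\,C_1^{2l}$ for an absolute constant $C_1$.  Consequently
\[
  \E(Z-eC_1)_+^2\le(eC_1)^{2-2l}\,\E Z^{2l}\le Cd\gamma .
\]
The lemma follows from
$(\|\Phi\Sigma U\|-eC_1)_+\le(Z-eC_1)_++\|\Phi''\Sigma U\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
The columns are unit vectors, so $G=G^\circ$.  Let $C_2$ be the constant of
Lemma~\ref{lem:tail}, and put $\lambda=144\eps$.  Use \eqref{eq:decouple}
with $h(z)=(z-4C_2^2\lambda)_+^2$.  Apply Lemma~\ref{lem:tail} to $\Sigma_2$
at level $C_2\lambda$, and then to $\Sigma_1$ at level $\lambda$.  With
\eqref{eq:block} and \eqref{eq:size}, we obtain
\[
  \E\bigl(\|E_{\Pi\Sigma}(U)\|-C\eps\bigr)_+^2
  \le Cd^2\bigl[\E(\Delta_k-\eps)_+^2+\eps^2e^{-q}\bigr]
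\]
for $k=D$, and also for $k=d$ when $d\ge\max\{2,q\}$.  Since $\Delta_k\le D$,
we have $\E(\Delta_k-\eps)_+^2\le D^2\,\Prob\{\Delta_k>\eps\}$.  Markov's
inequality completes the proof.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Random principal submatrices}

To apply Theorem~\ref{thm:main} we need to bound $\Delta_k$.  The estimates
of~\cite{RV,Tropp08} have a logarithmic factor in the leading term.  The
following version avoids it, at the price of involving submatrices of
size $q$.

\begin{proposition}\label{prop:sub}
Let $G$ be a symmetric $n\times n$ matrix, and let $\J$ contain each index
independently with probability $\alpha\in(0,1)$.  For every integer $q\ge1$,
we have $\E\|G[\J]\|^{2q}\le\alpha n\,\beta^{2q}$, where
\[
  \beta=\alpha\|G\|+2\sqrt\alpha\max_{|S|\le q}\|G_{[n],S}\|
  +\max_{|S|\le q}\|G[S]\| .
\]
\end{proposition}

\begin{proof}
Let $\zeta_i$ be the indicator of $i\in\J$.  The products
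$p_S=\prod_{i\in S}(\zeta_i-\alpha)/\sqrt{\alpha(1-\alpha)}$ form an
orthonormal basis of $L_2$, and $p_S$ has degree $|S|$.  On $\R^n\otimes L_2$
consider two orthogonal projections.  The first, $P$, is multiplication by
$\operatorname{diag}(\zeta_i)$.  The second, $O$, projects onto the span of
the vectors $e_i\otimes p_S$ with $i\in S$.

If $\psi$ lies in the range of $P$, its $i$-th coordinate is $\zeta_ig$ with
$g$ independent of $\zeta_i$.  The $i$-th coordinate of $(1-O)\psi$ is then
$\alpha g$, so $\|(1-O)\psi\|^2=\alpha\|\psi\|^2$.

Suppose also that $\psi$ has degree at most $q$, and let $\psi'=PG\psi$.
Then $\|\psi'\|^2=\langle\psi',G\psi\rangle$.  Split both vectors by $O$ and
$1-O$.  The matrix $G$ acts separately on the coefficient of each $p_S$, and
on that coefficient $O$ selects the coordinates in $S$.  The four terms add
up to at most $\beta\|\psi'\|\|\psi\|$.  Thus $\|PG\psi\|\le\beta\|\psi\|$.

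Finally, $P(e_i\otimes1)$ has degree one and squared norm $\alpha$, and $PG$
raises the degree by at most one.  Hence
\[
  \E\tr G[\J]^{2q}=\sum_i\|(PG)^qP(e_i\otimes1)\|^2\le\alpha n\,\beta^{2q}.
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rip}]
Let $G=\Phi^\T\Phi-I$ and $D=d+q$, so that $D/m\le\eps^2$ and
$\|G\|\le n/m$.  If $2D\ge n$, then $\|G\|\le2\eps$ and we are done.
Otherwise take $\alpha=2D/n$.  For $|S|\le q$,
\[
  \|G_{[n],S}\|\le\|\Phi\|\|\Phi_S\|+1\le(1+\sqrt2)\sqrt{n/m}.
\]
Hence $\beta\le2D/m+7\sqrt{D/m}+\eps\le10\eps$.  By Chebyshev's inequality,
$|\J|\ge D$ with probability at least $1/2$.  So
Proposition~\ref{prop:sub} gives $\E\Delta_D^{2q}\le4D(10\eps)^{2q}$, and
$(4D)^{1/2q}\le C$.  Theorem~\ref{thm:main} and Markov's inequality bound the
probability of distortion above $C\eps$ by $e^{-2q}\le\delta$.
\end{proof}

\subsection{Two examples}

\begin{proof}[Proof of Corollary~\ref{cor:srtt}]
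The matrix $\Phi=\sqrt{n/m}\,RH$ has $\|\Phi\|^2=n/m$.  Each entry of
$\Phi^\T\Phi$ is an average of $m$ numbers in $[-K^2,K^2]$ drawn without
replacement, and $\E\Phi^\T\Phi=I$.  Let $q=\lceil\log(2d/\delta)\rceil$.  By
Hoeffding's inequality and a union bound, all entries of $\Phi^\T\Phi-I$ are
at most $\eps/q$ in absolute value, except with probability
\[
  2n^2\exp\bigl(-m\eps^2/(2K^4q^2)\bigr)\le\delta .
\]
On this event $\Phi$ has the restricted isometry property of order $q$ and
level $\eps$.  Apply Corollary~\ref{cor:rip}, and rescale $\eps$ and $\delta$
by constant factors.
\end{proof}

The second example is a signed variant of the code-based matrices
of~\cite{DeVore,KN}.  Let $b$ be a power of two, let $\mathbb F$ be the field
with $2b$ elements, and fix $k\ge2$ and distinct nonzero points
$t_1,\dots,t_s\in\mathbb F$.  For each $g\in[s]$, identify $\mathbb F$ with
the $2b$ signed basis vectors of $\R^b$ in such a way that $a$ and $a+t_g^k$
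are opposite vectors.  Let $\Phi$ have one column
$s^{-1/2}(p(t_1),\dots,p(t_s))$ for each polynomial $p$ of degree less than
$k$.  Thus $m=sb$ and $n=(2b)^k$, and each column has $s$ nonzero entries.

The values of a uniformly random $p$ are uniform and pairwise independent, so
$\Phi\Phi^\T=(n/m)I$.  Two distinct columns are equal in at most $k-1$
blocks, opposite in at most $k$ blocks, and orthogonal in the rest.  So the
coherence is at most $k/s$.  Corollary~\ref{cor:rip} therefore applies as
soon as
\[
  s\ge\frac{kq}\eps,\qquad m\ge\frac{d+q}{\eps^2},\qquad
  q=\lceil\log(2d/\delta)\rceil .
\]
For bounded $k$ and $d\ge Cq^2k^2$, the constraint $s<2b$ is compatible with
meeting both bounds up to constants.  A fixed algebraic matrix, with only the
order and signs of its columns random, then attains the Nelson--Nguyen
parameters.

\section{Scope and limitations}

\begin{itemize}
\item Theorem~\ref{thm:main} requires $q\ge\log d$.  For smaller $q$ the
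  proof gives the upper bound with an extra factor $d^{1/q}$.  We do not know
  whether this factor is needed.
\item Some loss in the failure probability of Theorem~\ref{thm:tail} is
  unavoidable.  CountSketch is an exact isometry on a coordinate subspace
  except with probability at most $d^2/m$, but as a subspace embedding it
  needs $m$ of order $d^2/(\eps^2\delta)$~\cite{LL}.  We have not optimized
  the powers of $d$ or the constants.
\item The permutation cannot be dropped.  The subsampled Hadamard transform
  with signs alone has well-conditioned random column sets in the range of
  Corollary~\ref{cor:srtt}, and yet it needs order $d\log d$
  rows~\cite{Tropp11}.
\item The theorems reduce the embedding problem to the estimation of
  $\Delta_k$, which still has to be done for each sketch.  They concern
  two-sided distortion, and say nothing about one-sided injectivity when the
  upper edge is large.
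\end{itemize}

\end{document}
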